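# Associators, R-matrices and an exact cyclicity criterion for shifted Yangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hernandez and Zhang proved cyclicity theorems and constructed R-matrices for tensor products of simple modules over shifted Yangians, when one factor is positive or negative. In every finite type, we prove that their whole category $\mathcal O^{sh}$ is monoidal. We construct a nonzero R-matrix for every pair of simple modules at every spectral parameter, and we determine the exact pole orders. When $W$ is a real simple module and $V$ is any simple module, we give a necessary and sufficient condition for $V\otimes W$ to be cyclic in terms of the q-character of $V$.

## 1. Introduction

We follow the notation of [HZ]. Let $\mathfrak g$ be a complex simple Lie algebra with Dynkin nodes $I$, and let $Y_\mu$ be its shifted Yangians. The coproducts $\Delta=\Delta_{\mu,\nu}:Y_{\mu+\nu}\to Y_\mu\otimes Y_\nu$ of [FKPRW] define a tensor product on $\mathcal O^{sh}=\bigoplus_\mu\mathcal O_\mu$. They are not coassociative.

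The simple objects are the modules $L(f)$, where $f=(f_i)$ lies in the group $\mathcal R$ of $I$-tuples of ratios of monic polynomials. Let $\mathcal D\subset\mathcal R$ consist of the tuples of polynomials. For $p\in\mathcal D$, the one-dimensional module $L(p)$ is called *positive* and $L(p^{-1})$ is called *negative*. The spectral shift of $V$ by $a$ is $V(a)$.

A top graded module is *cyclic* if its top vector generates it, and *cocyclic* if every nonzero submodule contains its top vector. These are the highest and co-highest $\ell$-weight modules of [HZ]. A simple module $W$ is *real* if $W\otimes W$ is simple.

### Previously known results

* The main theorem of [HZ, Theorem 4.8] concerns a positive module $P$ and a negative module $N$. If $V$ is cyclic, so are $P\otimes V$ and $V\otimes N$. If $V$ is cocyclic, so are $V\otimes P$ and $N\otimes V$. For simple $V$ this gives polynomial R-matrices for the pairs $(P,V)$ and $(V,N)$.
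* Whether $\mathcal O^{sh}$ is monoidal was left open in [HZ, Remark 3.13]. Zhang [Z1] constructed associators when one of the three factors is one-dimensional, and applied them to R-matrices. He later extended the unitriangular parts of the universal R-matrix to shifted Yangians [Z2].
* For simply-laced $\mathfrak g$, Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes [KLLPW] proved generic simplicity of tensor products of simple modules, using new R-matrices. They state the expectation that these belong to a system of renormalized R-matrices.
* For finite-dimensional modules over the ordinary Yangian, Gautam and Wendlandt [GW] gave a sufficient condition for cyclicity in terms of poles of the currents.

### New results

**Theorem A.** *The category $\mathcal O^{sh}$ is monoidal. Its associators are given by universal unipotent elements $\Phi_{\mu,\nu,\rho}$ in a completion of $Y_\mu\otimes Y_\nu\otimes Y_\rho$, and they depend polynomially on spectral parameters.*

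Let $V=L(e)$. For $p\in\mathcal D$, regard the R-matrix $L(p)\otimes V(z)\to V(z)\otimes L(p)$ of [HZ] as an operator $Q^V_p(z)$ on $V$. Put $Q^V_{p/q}=Q^V_p(Q^V_q)^{-1}$. Section 2 expresses these operators through the Cartan currents.

**Theorem B.** *Let $V$ and $W=L(f)$ be arbitrary simple modules. The normalized R-matrix $R_{V,W}(z):V(z)\otimes W\to W\otimes V(z)$ is rational on each weight space. Its pole orders at $z=0$, over all weight spaces, have a finite maximum $o(V,W)$, and*
$$o(V,W)=\text{the pole order of }Q_f^V(z)^{-1}\text{ at }z=0 .$$
*Thus $r_{V,W}=z^{o(V,W)}R_{V,W}(z)|_{z=0}$ is a nonzero morphism $V\otimes W\to W\otimes V$. With associators inserted, the $R_{V,W}(z)$ satisfy the Yang–Baxter equation.*

Replacing $V$ by $V(a)$ gives the same statement at $z=a$.

Every $\ell$-weight of $V$ has the form $em$ with $m=\prod_s A_{i_s,a_s}^{-1}$ [HZ, Proposition 5.8]. We call these $m$ the *monomials of $V$*; they are the terms of its normalized q-character. Put
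$$\langle m,f\rangle=\sum_s \operatorname{ord}_{u=a_s}f_{i_s}(u),$$
where zeros count positively and poles negatively.

**Theorem C.** *Let $V=L(e)$ and $W=L(f)$ be simple.*

1. *Suppose $V$ or $W$ is real. Then $V\otimes W$ has a simple head and $W\otimes V$ has a simple socle, both isomorphic to $\operatorname{Im}r_{V,W}$. Moreover,*
$$V\otimes W\text{ is cyclic}\iff W\otimes V\text{ is cocyclic}\iff o(V,W)=0 .$$
2. *Suppose $W$ is real. Then $o(V,W)=\max_m\langle m,f\rangle$, the maximum being over the monomials of $V$. Hence*
$$V\otimes W\text{ is cyclic}\iff \langle m,f\rangle\le 0\text{ for every monomial }m\text{ of }V.$$
3. *Let $V_1,\dots,V_n$ be simple, with at most one not real. Then $V_1\otimes\dots\otimes V_n$ is cyclic (respectively simple) if and only if $V_k\otimes V_l$ is cyclic (respectively simple) for all $k<l$.*
4. *$V$ is real if and only if $Q^V_e(z)^{-1}$ is regular at $0$, with value the projection onto the top weight space.*

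Positive and negative modules are real. For simple modules, the theorem of [HZ] is the case in which these conditions hold trivially: either $V$ is one-dimensional, or $f$ has no zeros. For non-real $W$ we prove only that the inequalities in (2) are necessary for cyclicity.

**Example.** Take $\mathfrak g=\mathfrak{sl}_2$, $V=L(u^{-1})$, and the Kirillov–Reshetikhin module $W=L((u+k)/u)$. The monomials of $V(a)$ are $1$ and $A_a^{-1}A_{a-1}^{-1}\cdots A_{a-j}^{-1}$ for $j\geq 0$. So $V(a)\otimes W$ fails to be cyclic exactly for $a=-1,\dots,-k$, and the R-matrix has simple poles there.

### Credit for methods

Lemmas 1 and 3 are due to Zhang [Z1, Z2], and generic simplicity in Lemma 4 is in [KLLPW] for simply-laced types. We reprove them in the form needed. Lemma 2 adapts a device from [GTLW]. Proposition 6 extends [HZ, Proposition 7.2], which follows an idea of [FM].

For finite-dimensional modules over quantum affine algebras, the analogues of C(1) and C(3) are in [KKKO] and [H]. We follow the strategy of [KKKO]. Their argument uses dual objects, which are not available here, and Lemma 8 replaces that step. Formulas related to C(2), for modules attached to cluster monomials, appear in [C, F].

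## 2. Preliminaries

We omit coweight subscripts when they are clear. For $g=\sum g_nt^n$, put $x_i^\pm[g]=\sum g_nx^\pm_{i,n}$ and $g^a(t)=g(t+a)$. Then $V(a)$ is the pullback of $V$ by
$$\tau_a:\quad x_i^\pm[g]\mapsto x_i^\pm[g^a],\qquad \xi_i(u)\mapsto\xi_i(u-a).$$

### 2.1. Quoted facts

Besides [HZ, Theorem 4.8], we use the following.

**(P1)** [HZ, Theorem 2.2]. Multiplication gives $Y^<\otimes Y^=\otimes Y^>\cong Y$, where the factors are generated by the $x^-$, the $\xi$ and the $x^+$ respectively. Reordering generators also gives $Y=Y^>Y^=Y^<$. Put $Y^+=Y^=Y^>$ and $Y^-=Y^<Y^=$. A subscript $(k)$ denotes the part whose weights have height $k$.

**(P2)** [HZ, Lemma 2.5]. With $\langle\ \rangle_+$ denoting the part in negative powers of $u$,
$$\begin{aligned}
\Delta x_i^+(u)&\equiv x_i^+(u)\otimes1+\langle\xi_i(u)\otimes x_i^+(u)\rangle_+ &&\bmod \textstyle\sum_{k>0}Y^-_{(-k)}\otimes Y^+_{(k+1)},\\
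\Delta x_i^-(u)&\equiv 1\otimes x_i^-(u)+\langle x_i^-(u)\otimes\xi_i(u)\rangle_+ &&\bmod \textstyle\sum_{k>0}Y^-_{(-k-1)}\otimes Y^+_{(k)},\\
\Delta \xi_i(u)&\equiv \xi_i(u)\otimes\xi_i(u) &&\bmod \textstyle\sum_{k>0}Y^-_{(-k)}\otimes Y^+_{(k)}.
\end{aligned}$$

**(P3)** [HZ, §4.1]. For $p\in\mathcal D$, the modules $L(p)\otimes V$ and $V\otimes L(p)$ are pullbacks of $V$ by homomorphisms $\iota_1^p$ and $\iota_2^p$. Both send $\xi_i(u)$ to $p_i(u)\xi_i(u)$. The first sends $x_i^+[g]$ to $x_i^+[p_ig]$ and fixes $x_i^-[g]$. The second sends $x_i^-[g]$ to $x_i^-[p_ig]$ and fixes $x_i^+[g]$.

Call $p$ *pure* if each $p_i$ is a power of $u$. For pure $p$ these maps are shift homomorphisms, hence injective, and $\iota_2^p$ maps $Y^+$ onto $Y^+$.

**(P4)** [HZ, Theorem 2.3], from [FKPRW]. The maps $\Delta^L=(\Delta\otimes1)\Delta$ and $\Delta^R=(1\otimes\Delta)\Delta$ into $Y_\mu\otimes Y_\nu\otimes Y_\rho$ agree if $\nu$ is antidominant. The family $\Delta$ is uniquely determined by three properties:

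* $\Delta_{0,0}$ is the Yangian coproduct.
* $\Delta\iota_1^p\iota_2^q=(\iota_1^p\otimes\iota_2^q)\Delta$ for pure $p,q$.
* For antidominant $\mu,\nu$, we have $\Delta x_i^+[g]=x_i^+[g]\otimes1$ if $\deg g<-\langle\mu,\alpha_i\rangle$, and $\Delta x_i^-[g]=1\otimes x_i^-[g]$ if $\deg g<-\langle\nu,\alpha_i\rangle$.

**(P5)** [HZ, Theorems 3.14 and 9.5]. The Grothendieck ring is commutative, and a tensor product of simple modules has finite length.

**(P6)** [HZ, Theorem 8.4 and Lemma 2.7]. For each simple $V$ there are series $G_i(u)\in Y^=((u^{-1}))$, with leading terms $u^{N_i}$, which act on $V$ as polynomials in $u$ and satisfy
$$G_i(u)\,x_i^-[g]\,G_i(u)^{-1}=x_i^-\Big[\tfrac{u-t+d_i}{u-t}\,g\Big].$$
These are the truncation series, denoted $A_i(u)$ in [HZ].

**Lemma 1.** *For all $p\in\mathcal D$ and $a\in\mathbb C$,*
$$(\iota_1^p\otimes1)\Delta=\Delta\iota_1^p,\qquad (1\otimes\iota_2^p)\Delta=\Delta\iota_2^p,\qquad(\tau_a\otimes\tau_a)\Delta=\Delta\tau_a .$$

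*Proof.* Consider the first identity with target $Y_\mu\otimes Y_\nu$. If $\mu$ is antidominant, it is the coassociativity in (P4), evaluated on $L(p)$ in the first factor. In general, choose a pure $q$ such that $\iota_1^q$ embeds $Y_\mu$ in an antidominantly shifted Yangian. After applying $\iota_1^q\otimes1$, both sides become $\Delta\iota_1^{qp}$. The second identity is symmetric.

We have $\tau_a\iota_k^p=\iota_k^{p^a}\tau_a$. Also, $\tau_a$ is a Hopf automorphism of $Y_0$ and $\deg g^a=\deg g$. Hence $(\tau_{-a}\otimes\tau_{-a})\Delta\tau_a$ has the three properties in (P4), so it equals $\Delta$. ∎

### 2.2. Cartan operators

The defining relations give
$$\xi_i(u)\,x_j^\pm[g]\,\xi_i(u)^{-1}=x_j^\pm\Big[\Big(\tfrac{u-t+d_{ij}}{u-t-d_{ij}}\Big)^{\pm1}g\Big].$$
Write $\log(u^{-\langle\mu,\alpha_i\rangle}\xi_i(u))=\sum_{r\ge0}h_{i,r}u^{-r-1}$. Then $\operatorname{ad}h_{i,r}$ multiplies $g$ by $\pm(2d_{ij}t^r+\text{lower terms})$. The matrix $(d_{ij})$ is invertible. So, as in [GTL], there are linear combinations $\pi_{i,r}$ of the $h_{j,s}$, with coefficients independent of $\mu$, such that
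$$[\pi_{i,r},x_j^\pm[g]]=\pm\delta_{ij}\,x_j^\pm[t^rg].$$

For $f\in\mathcal R$, put $n_i=\deg f_i$ and $\lambda=\sum n_i\varpi_i^\vee$. Expand $\log(z^{-n_i}f_i(t+z))=\sum_r\gamma_{i,r}(z)t^r$ at $z=\infty$, and define
$$S_f(z)=\exp\Big(-\sum_{i,r}\gamma_{i,r}(z)\pi_{i,r}\Big)\in1+z^{-1}Y^=[[z^{-1}]].$$
Then
$$S_f(z)\,x_i^\pm[g]\,S_f(z)^{-1}=x_i^\pm[(z^{-n_i}f_i^z)^{\mp1}g].\tag{1}$$

Let $M\in\mathcal O^{sh}$ be top graded, with top vector $m_0$. The weight space of weight $\operatorname{wt}(m_0)-\beta$ has *depth* $\operatorname{ht}\beta$. The depth $n$ part $M^n$ is finite-dimensional and is unchanged by spectral shifts. Submodules are graded by depth.

On this weight space, define $Q_f^M(z)$ to be $z^{\langle\lambda,\beta\rangle}S_f(z)$ divided by the eigenvalue of $S_f(z)$ on $m_0$. These operators are multiplicative in $f$, commute with $Y^=$, and preserve every submodule. By (1),
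$$Q_f^M(z)m_0=m_0,\qquad Q_f^M(z)\,x_i^\pm[g]=x_i^\pm[(f_i^z)^{\mp1}g]\,Q_f^M(z).\tag{2}$$

Let $V=L(e)$ and $p\in\mathcal D$. By (2), $Q_p^V(z)$ is polynomial, and $Q^V_p(a)$ is the normalized morphism $L(p)\otimes V(a)\to V(a)\otimes L(p)$. So every $Q_f^V(z)$ is rational on each weight space. By [HZ, Proposition 5.8], on the $\ell$-weight space of $e\prod_sA_{i_s,a_s}^{-1}$ it has the single eigenvalue
$$\prod_s f_{i_s}(a_s+z).\tag{3}$$

## 3. Proof of Theorem A

### 3.1. Unipotent elements

For $k,l\ge0$, let $Y[k,l]$ be the span of the words in the generators that have height $k-l$ and contain at most $l$ letters $x^-$. By (P1),
$$Y[k,l]=\bigoplus_{j\le l}Y^<_{(-j)}Y^+_{(k-l+j)}.\tag{4}$$
We have $Y[k,l]\,Y[k',l']\subset Y[k+k',l+l']$ and $Y[k,l]\subset Y[k+1,l+1]$. Checking on generators with (P2) therefore gives
$$\Delta Y[k,l]\subset\sum_{j\ge0}Y[k,j]\otimes Y[j,l].\tag{5}$$

Define the complete graded algebra
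$$\mathcal T(\mu_1,\dots,\mu_n)=\prod_{l_1,\dots,l_{n-1}\ge0}Y_{\mu_1}[0,l_1]\otimes Y_{\mu_2}[l_1,l_2]\otimes\dots\otimes Y_{\mu_n}[l_{n-1},0].$$
The displayed component has *degree* $\sum l_k$. For a homogeneous tensor $y_1\otimes\dots\otimes y_n$ in it, this equals $\sum_k k\operatorname{ht}(y_k)$. Identities involving such elements are read in each multi-weight separately, where all sums are finite.

An element is *unipotent* if its degree zero part is $1$. The unipotent elements form a group. By (5), applying $\Delta$ to one factor preserves unipotence. Elements of $\mathcal T$ act on tensor products of modules in $\mathcal O^{sh}$. Indeed, weights are bounded above, so on a given vector only finitely many values of $l_{n-1}$ contribute, then only finitely many values of $l_{n-2}$, and so on.

We write $\Phi:\alpha\Rightarrow\beta$ if $\Phi\,\alpha(y)=\beta(y)\,\Phi$ for all $y$.

Put $T=\sum_i\pi_{i,1}$, and let $T^{(n)}$ be the sum of its copies in the $n$ tensor factors. By (P2), the degree zero part of $\Delta\pi_{i,r}$ is $\pi_{i,r}\otimes1+1\otimes\pi_{i,r}$. So every iterated coproduct sends $T$ to $T^{(n)}$ plus terms of positive degree.

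**Lemma 2.** *Let $\mathcal A=Y_{\mu_1}\otimes\dots\otimes Y_{\mu_n}$ and $\sigma_z=\bigotimes_{k=1}^n\tau_{(k-2)z}$. Let $\mathcal B\subset\mathcal A$ be a subspace stable under $\operatorname{ad}T^{(n)}$ and under all $\sigma_z$, $z\in\mathbb C$. If $y\in\mathcal T$ is homogeneous of degree $d>0$ and $[T^{(n)},y]\in\mathcal B$, then $y\in\mathcal B$.*

*Proof.* Let $\operatorname{ht}$ also denote the derivation that multiplies a homogeneous element by its height. On generators one checks that
$$\tau_z\circ\operatorname{ad}T=(\operatorname{ad}T+z\operatorname{ht})\circ\tau_z .$$
Since $y$ has total height zero, it follows that
$$\sigma_z[T^{(n)},y]=(\operatorname{ad}T^{(n)}+dz)\,\sigma_zy .$$
Thus $\operatorname{ad}T^{(n)}+dz$ kills the image of $\sigma_zy$ in $(\mathcal A/\mathcal B)[z]$. This operator is injective, as one sees from the leading coefficient in $z$. Hence $\sigma_zy\in\mathcal B[z]$. Now set $z=0$. ∎

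It follows that **there is at most one unipotent intertwiner between two iterated coproducts**. Indeed, a lowest nonzero component of the difference of two intertwiners would have positive degree and commute with $T^{(n)}$. This contradicts Lemma 2 with $\mathcal B=0$.

### 3.2. A one-dimensional middle factor

**Lemma 3.** *For $p\in\mathcal D$ and all $\mu,\nu$, there is a unipotent $\Theta_{\mu,\nu}\in\mathcal T(\mu,\nu)$ with*
$$\Theta_{\mu,\nu}:(\iota_2^p\otimes1)\Delta\Rightarrow(1\otimes\iota_1^p)\Delta .$$

*Proof.* Replace $p$ by $p^z$, and call the two homomorphisms $\alpha$ and $\beta$. They are polynomial in $z$. Let $S=S_p(z)$, let $\lambda$ be the coweight of $p$, and let $\kappa$ multiply elements of weight $\eta$ by $z^{-\langle\lambda,\eta\rangle}$. By (1), the map $\phi=\kappa\circ\operatorname{Ad}S$ satisfies $\phi\,\iota_1^{p^z}=\iota_2^{p^z}$. Lemma 1 gives
$$\alpha=(\phi\otimes1)\,\Delta\,\iota_1^{p^z},\qquad\beta=(1\otimes\phi^{-1})\,\Delta\,\phi\,\iota_1^{p^z}.$$
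Since $\Delta\kappa=(\kappa\otimes\kappa)\Delta$, we obtain $\Theta(z):\alpha\Rightarrow\beta$ with
$$\Theta(z)=(1\otimes S^{-1})\cdot(\kappa\otimes1)(\Delta S)\cdot(S^{-1}\otimes1).$$
Its component $\Theta_l(z)$ of degree $l$ lies in $(Y^-_{(-l)}\otimes Y^+_{(l)})((z^{-1}))$, and $\Theta_0=1$.

Suppose first that $\nu$ is antidominant. We claim that an element of $Y_\nu^+$ of positive height commuting with all $x^-_{j,n}$ is zero. By (P3), it pulls back to such an element of $Y_0^+$. The adjoint action of $\mathfrak g$ on $Y_0$ is locally finite, so its lowest weights are antidominant. A nonzero sum of positive roots is not antidominant. This proves the claim.

By (P2), both $\alpha(x^-_{j,n})$ and $\beta(x^-_{j,n})$ equal $1\otimes x^-_{j,n}$ plus terms whose first factor has negative height. The intertwining equation therefore expresses $[\Theta_l,1\otimes x^-_{j,n}]$ through $\Theta_0,\dots,\Theta_{l-1}$, with coefficients polynomial in $z$. By induction on $l$, the coefficients of negative powers of $z$ in $\Theta_l$ commute with all $1\otimes x^-_{j,n}$. They vanish by the claim. So each $\Theta_l$ is polynomial, and we take $\Theta_{\mu,\nu}=\Theta(0)$.

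For general $\nu$, choose a pure $q$ with $\iota_2^q:Y_\nu\to Y_{\nu'}$ and $\nu'$ antidominant. By (P3), $\Theta_{\mu,\nu'}$ has a unipotent preimage under $1\otimes\iota_2^q$. This preimage is an intertwiner by Lemma 1, because $\iota_2^q$ is injective and commutes with $\iota_1^p$. ∎

### 3.3. The general associator

Fix $\mu,\nu,\rho$. Choose a pure $p$ with $\iota_1^p:Y_\nu\to Y_{\nu'}$ and $\nu'$ antidominant. Put $j=1\otimes\iota_1^p\otimes1$. Lemmas 3 and 1 give
$$\begin{aligned}
\Theta_{\mu,\nu'}^{-1}\otimes1&:\ j\Delta^L\Rightarrow(\iota_2^p\otimes1\otimes1)\Delta^L,\\
(1\otimes\Delta)(\Theta_{\mu,\nu'+\rho})&:\ (\iota_2^p\otimes1\otimes1)\Delta^R\Rightarrow j\Delta^R .
\end{aligned}$$
The target of the first line equals the source of the second by (P4), because their middle coweight is $\nu'$. The product of the two elements is therefore a unipotent intertwiner $\Phi':j\Delta^L\Rightarrow j\Delta^R$ in $\mathcal T(\mu,\nu',\rho)$.

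We show that $\Phi'$ descends along $j$. The subalgebra $\mathcal B=\operatorname{Im}j$ contains $T^{(3)}$, because $\iota_1^p(T)=T$ for pure $p$. It is stable under $\sigma_z=\tau_{-z}\otimes1\otimes\tau_z$. Take the degree $d$ part of
$$\Phi'\cdot j\Delta^L(T)=j\Delta^R(T)\cdot\Phi'.$$
If $\Phi'_0,\dots,\Phi'_{d-1}\in\mathcal B$, it shows that $[T^{(3)},\Phi'_d]\in\mathcal B$. Lemma 2 then gives $\Phi'_d\in\mathcal B$.

By induction, $\Phi'=j(\Phi)$. The map $\iota_1^p$ is injective and respects each summand in (4), so $\Phi\in\mathcal T(\mu,\nu,\rho)$. It is unipotent, and $\Phi:\Delta^L\Rightarrow\Delta^R$.

Thus $\Phi$ defines natural isomorphisms $(U\otimes V)\otimes W\to U\otimes(V\otimes W)$. They are polynomial in spectral parameters because $\tau_a$ is. The two sides of the pentagon identity are unipotent intertwiners between the same iterated coproducts, so they agree by uniqueness. The module $L(1)$ is a strict unit by (P3). The triangle axiom holds because $\Phi_{\mu,0,\rho}=1$, by (P4) and uniqueness. This proves Theorem A. ∎

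From now on we suppress associators where coherence permits. They fix top vectors.

## 4. Proof of Theorem B

"Generic" means outside a countable set. Let $V$ and $W=L(f)$ be simple, with top vectors $v_0,w_0$. Write $f=p/q$ with $p,q\in\mathcal D$.

**Lemma 4.** *For generic $a$, the modules $V(a)\otimes W$ and $W\otimes V(a)$ are simple and isomorphic. The isomorphism preserving top vectors is the value of a map $R_{V,W}(z)$ that is rational in each depth. The number $o(V,W)$ is finite, and it is zero if $V\otimes W$ is cyclic.*

*Proof.* Put $P=L(p)$ and $N=L(q^{-1})$. By [HZ, Theorem 4.8], $W$ is a quotient of $P\otimes N$ and a submodule of $N\otimes P$. For generic $a$, formula (3) gives $P\otimes V(a)\cong V(a)\otimes P$. Theorem A then gives
$$V(a)\otimes(P\otimes N)\cong(P\otimes V(a))\otimes N,\qquad(N\otimes P)\otimes V(a)\cong N\otimes(V(a)\otimes P).$$
The first module is cyclic and the second is cocyclic. Hence $V(a)\otimes W$ is cyclic and $W\otimes V(a)$ is cocyclic. Exchanging $V$ and $W$ and using Lemma 1, we see that both are simple for generic $a$. They have the same highest $\ell$-weight, so they are isomorphic.

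Fix a depth. Choose $y_k\in Y^<$ such that the vectors $y_k(v_0\otimes w_0)$ form a basis in that depth for one value of $a$, hence for all but finitely many. The isomorphism sends them to $y_k(w_0\otimes v_0)$. Both families are polynomial in $a$, which proves rationality.

By (P5), $V\otimes W$ is generated by its part of depth at most $d$, for some $d$. Apply Nakayama's lemma in each depth. Over the local ring $\mathbb C[z]_{(z)}$, the module $V(z)\otimes W$ is then generated by the same part. So the pole order of $R_{V,W}$ on that part bounds its pole order everywhere. If $V\otimes W$ is cyclic, take $d=0$. ∎

For simple $V_1,\dots,V_n$, choosing $b_1,\dots,b_n$ successively generic makes $\bigotimes V_k(b_k)$ simple. Such tuples are Zariski dense. A morphism from a simple module is determined by the image of its top vector. This gives the Yang–Baxter equation and the identity $R_{W,V}(-z)R_{V,W}(z)=1$.

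Let $w_0^*$ be the coefficient of $w_0$, and put $\epsilon=w_0^*\otimes1:W\otimes M\to M$. The *corner* of a map $\varphi:M\otimes W\to W\otimes M'$ is
$$c(\varphi):M\to M',\qquad v\mapsto\epsilon\varphi(v\otimes w_0).$$
A vector is *singular* if all $x^+_{i,n}$ kill it.

**Lemma 5.** *Let $M,M'\in\mathcal O^{sh}$.*

(a) $M\otimes W=Y^<\cdot(M\otimes w_0)$.

(b) *In $M\otimes W$ we have $x_i^-[q_ig](v\otimes w_0)=x_i^-[p_ig]v\otimes w_0$. On $W\otimes M$ we have*
$$\epsilon\, x_i^-[g]=x_i^-[g]\,\epsilon,\qquad\epsilon\,\xi_i(u)=f_i(u)\xi_i(u)\,\epsilon,\qquad\epsilon\, x_i^+[q_ig]=x_i^+[p_ig]\,\epsilon .$$

(c) *$\epsilon$ is injective on the singular vectors of $W\otimes M$.*

(d) *A module morphism $M\otimes W\to W\otimes M'$ with zero corner is zero.*

*Proof.* (a) By (P2), $x^-_{i,n}(v\otimes w)$ equals $v\otimes x^-_{i,n}w$ plus terms whose second factor is no deeper than $w$. Use induction on the depth in $W$.

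(b) The scalar $w_0^*(x_i^+[g]x_i^-[h]w_0)$ is the coefficient of $u^{-1}$ in $g(u)h(u)f_i(u)$. It vanishes if $q_i$ divides $g$ or $h$. Since $W$ is simple, this gives $w_0^*x_i^+[q_ig]=0$ and $x_i^-[q_ig]w_0=0$. All four identities now follow from (P2).

(c) Let $h'$ be the component of least $W$-depth of a nonzero singular vector. By (P2), $(x^+_{i,n}\otimes1)h'=0$ for all $i,n$. Since $W$ is simple, $h'\in w_0\otimes M$.

(d) If $c(\varphi)=0$, then (a) and (b) give $\epsilon\varphi=0$. A nonzero submodule contains a nonzero singular vector, so (c) forces $\operatorname{Im}\varphi=0$. ∎

**Proposition 6.** $c(R_{V,W}(z))=Q_f^V(z)^{-1}$.

*Proof.* Call this corner $c$. It fixes $v_0$. Lemma 5(b), applied to $V(z)$, gives
$$c\,x_i^-[p_i^zg]=x_i^-[q_i^zg]\,c$$
as operators on $V$. By (2), the operators $c\,Q_p^V(z)$ and $Q_q^V(z)$ both fix $v_0$ and have the same commutation relations with the $x_i^-[g]$. So they are equal. ∎

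The morphism $r_{V,W}$ is nonzero by definition. By Lemma 5(d), its corner is nonzero. By Proposition 6, this corner is the value at $0$ of $z^{o(V,W)}Q_f^V(z)^{-1}$. Hence $Q_f^V(z)^{-1}$ has pole order exactly $o(V,W)$. This proves Theorem B. ∎

## 5. Heads, socles and several factors

Let $M=V_1\otimes\dots\otimes V_n$ be a product of simple modules, and let $W=L(f)$ be simple. Moving $W$ past one factor at a time, using the morphisms $r$ and associators, defines
$$r_{M,W}:M\otimes W\to W\otimes M,\qquad r_{W,M}:W\otimes M\to M\otimes W.$$

**Lemma 7.** *For each submodule $S\subset M$,*
$$r_{M,W}(S\otimes W)\subset W\otimes S,\qquad r_{W,M}(W\otimes S)\subset S\otimes W.$$

*Proof.* Put $M_b=\bigotimes V_k(b_k)$. Let $R_b(z):M_b(z)\otimes W\to W\otimes M_b(z)$ be the composite of the $R_{V_k,W}(z+b_k)$ and associators. If $M_b$ is simple, this is its normalized R-matrix, so
$$c(R_b(z))=Q_f^{M_b}(z)^{-1}.$$
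In each depth, the Laurent coefficients of both sides at $z=\infty$ are polynomial in $b$. By Zariski density, the identity also holds at $b=0$. In particular, $c(R_0(z))$ preserves $S$.

For generic $a$, the induced morphism $S(a)\otimes W\to W\otimes(M/S)(a)$ therefore has zero corner. It vanishes by Lemma 5(d). So $R_0(z)$ maps $S\otimes W$ into $W\otimes S$ over $\mathbb C(z)$. It maps onto it by a dimension count in each depth.

The map $R_0(-z)^{-1}$ is a composite of the $R_{W,V_k}(z)$ and associators. Multiply $R_0(z)$ by $z^{\sum o(V_k,W)}$ and $R_0(-z)^{-1}$ by $z^{\sum o(W,V_k)}$, then set $z=0$. ∎

Let $M_1,M_2,M_3$ be top graded, and let $X\subset M_1\otimes M_2$ and $Z\subset M_2\otimes M_3$ be submodules. Write
$$X\preceq Z\ \text{ if }\ \Phi(X\otimes M_3)\subset M_1\otimes Z,\qquad Z\preceq X\ \text{ if }\ M_1\otimes Z\subset\Phi(X\otimes M_3).$$

**Lemma 8.** *Suppose $A\preceq B$ in either sense.*

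(i) *If $M_2$ is simple and $A\ne0$, then $B$ is its whole ambient module.*

(ii) *If $M_2$ is cyclic and $A$ contains the top vector, then $B$ is its whole ambient module.*

(iii) *If $M_2$ is cocyclic and $A\neq0$, then $B$ contains the top vector.*

*Proof.* Consider a vector in a twofold tensor product that is homogeneous for total depth. Its *initial term* is its component of least depth in the first factor. Let $\operatorname{in}X$ be the span of the initial terms of such vectors in $X$. It has the same graded dimension as $X$.

By (P2), both $\operatorname{in}X$ and $\operatorname{in}Z$ are stable under
$$x^+_{i,n}\otimes1,\qquad1\otimes x^-_{i,n},\qquad\text{and the coefficients of }\xi_i(u)\otimes\xi_i(u).\tag{6}$$
Indeed, these are the parts of the coproducts whose first factor has greatest height.

In the triple product, define initial terms by minimizing the depth in $M_1$ minus the depth in $M_3$. The operator $\Phi-1$ strictly increases this quantity. Hence
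$$\operatorname{in}\Phi(X\otimes M_3)=\operatorname{in}X\otimes M_3,\qquad\operatorname{in}(M_1\otimes Z)=M_1\otimes\operatorname{in}Z .$$
In each equality the right side is contained in the left, and the graded dimensions agree.

Suppose $X\preceq Z$, so that $\operatorname{in}X\otimes M_3\subset M_1\otimes\operatorname{in}Z$. Let $N\subset M_2$ be the smallest subspace with $\operatorname{in}X\subset M_1\otimes N$. Let $N'$ be the largest subspace with $N'\otimes M_3\subset\operatorname{in}Z$. Applying linear forms on $M_1$ gives $N\subset N'$.

By (6), $N'$ is stable under $Y^>$, and $N$ is stable under $Y^<$. The space $N$ is also stable under $Y^=$, because
$$1\otimes\xi_i(u)=(\xi_i(u)^{-1}\otimes1)(\xi_i(u)\otimes\xi_i(u)).$$
So the submodule $YN=Y^>Y^=Y^<N$ lies in $N'$.

Suppose instead $Z\preceq X$. Take $N$ smallest with $\operatorname{in}Z\subset N\otimes M_3$, and $N'$ largest with $M_1\otimes N'\subset\operatorname{in}X$. Again $N\subset N'$. Now $N$ is stable under $Y^>$ and $Y^=$, while $N'$ is stable under $Y^<$. So $YN=Y^<Y^=Y^>N\subset N'$.

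In cases (i) and (ii) we have $YN=M_2$. Then $\operatorname{in}B$ is the whole module, and so is $B$. In case (iii), $YN$ contains the top vector of $M_2$. Then $\operatorname{in}B$ contains the top vector, and so does $B$. ∎

Let $U$ be a real simple module. Then $r_{U,U}=1$ by Lemma 4. Let $M$ be a product of simple modules, and let $r:E\to E'$ be either $r_{M,U}$ or $r_{U,M}$. For all submodules $S\subset E$ and $S'\subset E'$, we claim that, in $U\otimes M\otimes U$,
$$r(S)\preceq S,\qquad S'\preceq r^{-1}(S').\tag{7}$$

If $r=r_{M,U}$, then $r_{M\otimes U,U}=r\otimes1$ and $r_{U\otimes M,U}=1\otimes r$. Lemma 7 gives
$$r(S)\otimes U\subset U\otimes S,\qquad S'\otimes U\subset U\otimes r^{-1}(S').$$
If $r=r_{U,M}$, then $r_{U,U\otimes M}=1\otimes r$ and $r_{U,M\otimes U}=r\otimes1$. Lemma 7 gives
$$U\otimes r(S)\subset S\otimes U,\qquad U\otimes S'\subset r^{-1}(S')\otimes U.$$
This proves (7).

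**Proof of C(1).** Let $U$ be a real member of the pair $V,W$, and let $M$ be the other. Take $r=r_{V,W}\ne0$. By (7) and Lemma 8(i), every proper submodule of $V\otimes W$ lies in $\ker r$, and every nonzero submodule of $W\otimes V$ contains $\operatorname{Im}r$. This proves the assertion on heads and socles.

It also shows that cyclicity of $V\otimes W$ and cocyclicity of $W\otimes V$ are each equivalent to $r$ being nonzero in depth zero. That is the condition $o(V,W)=0$. ∎

**Proof of C(3).** Suppose $V_k\otimes V_l$ is cyclic for all $k<l$, so that each $r_{V_k,V_l}$ preserves top vectors. We prove by induction that $V_1\otimes\dots\otimes V_n$ is cyclic and $V_n\otimes\dots\otimes V_1$ is cocyclic.

For $n\ge2$, one of $V_1,V_n$ is real; call it $U$. Use $r=r_{M,U}$ if $U=V_n$, and $r=r_{U,M}$ if $U=V_1$.

* Let $M$ be the product of the other factors in increasing order, which is cyclic. Let $S\subset E$ be generated by the top vector. Then $r(S)$ contains the top vector, so (7) and Lemma 8(ii) give $S=E$.
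* Let $M$ be the product of the other factors in decreasing order, which is cocyclic. If $0\neq S'\subset E'$, then (7) and Lemma 8(iii) show that $r^{-1}(S')$ contains the top vector. Hence so does $S'$.

Conversely, suppose $V_1\otimes\dots\otimes V_n$ is cyclic, and fix $k<l$. In each depth, generation of $\bigotimes V_j(b_j)$ by its top vector is a Zariski open condition on $b$. So this module is cyclic for all $b$ in the subspace $b_k=b_l=0$ outside countably many proper subvarieties. Choose such a $b$ with all differences other than $b_k-b_l$ generic. Lemma 4 identifies the product with $(V_k\otimes V_l)\otimes M'$ for some $M'$. Hence $V_k\otimes V_l$ is cyclic.

By (P5), simplicity of a product does not depend on the order of its factors. So a simple product has simple pairwise products. Conversely, if all pairwise products are simple, the induction applies in both orders. The product is then cyclic and cocyclic, hence simple. ∎

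**Proof of C(4).** The corner of the identity of $V\otimes V$ is the projection onto the top weight space. By Theorem B, Proposition 6 and Lemma 5(d), the stated condition is equivalent to $r_{V,V}=1$. This holds if $V$ is real. Conversely, the proof of (7) used only $r_{U,U}=1$. So if $r_{V,V}=1$, the proof of C(1) shows that $\operatorname{Im}r_{V,V}=V\otimes V$ is simple. ∎

## 6. The q-character formula: proof of C(2)

Put $o=o(V,W)$ and
$$C=z^oQ_f^V(z)^{-1}\big|_{z=0}\in\operatorname{End}V.$$
By (3), the unique eigenvalue of $Q_f^V(z)^{-1}$ on the $\ell$-weight space $V_{em}$ has order $-\langle m,f\rangle$ at $0$. Hence
$$\langle m,f\rangle\le o,$$
with equality exactly when $C$ is not nilpotent on $V_{em}$. This holds for every simple $W$. With Lemma 4, it shows that the inequalities in C(2) are always necessary for cyclicity.

Now assume $W$ is real. It suffices to find a finite-dimensional submodule for $Y^=$ in $V$ on which $C$ is not nilpotent.

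**Step 1: the powers of $C$ are corners.** By C(3), $W_n=W^{\otimes n}$ is the simple module $L(f^n)$. Let $r_n$ be the nonzero morphism given by Theorem B for the pair $(V,W_n)$. Uniqueness of normalized R-matrices gives
$$R_{V,W_{n+1}}(z)=(1\otimes R_{V,W}(z))(R_{V,W_n}(z)\otimes1).$$
The composite $(1\otimes r_1)(r_n\otimes1)$ is nonzero. Otherwise $\operatorname{Im}r_n\preceq\ker r_1$ in $W_n\otimes V\otimes W$, and Lemma 8(i) would give $r_1=0$. By induction, $o(V,W_n)=no$. Proposition 6 now gives $c(r_n)=C^n$.

**Step 2: a vector in the image of $C^n$.** Let $\delta_n$ be the least depth in which $r_n$ is nonzero, and let $K$ be its image in that depth. Then $K$ is finite-dimensional, stable under $Y^=$, and consists of singular vectors. By Lemma 5(a) and minimality of $\delta_n$,
$$K=r_n(V^{\delta_n}\otimes w_0^{\otimes n}).$$

Choose a common eigenvector $h\in K$ of $Y^=$, and put $v=\epsilon h$. By Lemma 5(b) and (c), $v$ is a nonzero eigenvector of $Y^=$, and
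$$v\in C^nV^{\delta_n},\qquad x_i^+[p_i^ng]\,v=0\quad\text{for all }i\text{ and }g.\tag{8}$$

**Step 3: the depths $\delta_n$ are bounded.** Take the series $G_i(u)$ of (P6). Their eigenvalues $k_i(u)$ on $v$ are monic polynomials of degrees $N_i$, and these degrees depend only on $V$.

The defining relations admit an anti-involution that exchanges $x^\pm_{i,n}$ and fixes the $\xi_{i,r}$. Applying it to the relation in (P6) gives
$$G_i(u)\,x_i^+[g]\,v=k_i(u)\,x_i^+\Big[\Big(1-\frac{d_i}{u-t+d_i}\Big)g\Big]v .$$
The left side is polynomial in $u$. Taking the coefficient of $u^{-1}$ gives
$$x_i^+[k_i(t-d_i)\,g]\,v=0\quad\text{for all }g.$$

Consider the ideal of polynomials $b\in\mathbb C[t]$ such that $x_i^+[bg]v=0$ for all $g$. It contains $p_i^n$ by (8), and it contains a nonzero polynomial of degree $N_i$. It therefore contains $p_i^N$, where $N=\max_iN_i$.

By (P3), $v$ is thus a highest $\ell$-weight vector in $L(p^N)\otimes V$. So this module has a composition factor whose top weight lies in depth $\delta_n$. The module is independent of $n$ and has finite length by (P5). Hence there is a $\delta$ with $\delta_n\le\delta$ for all $n$.

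By (8), every power of $C$ is nonzero on the finite-dimensional space $\bigoplus_{j\le\delta}V^j$. So $C$ is not nilpotent on one of its $\ell$-weight spaces $V_{em}$, and for this monomial $\langle m,f\rangle=o$. This proves the formula for $o(V,W)$. The cyclicity criterion follows from C(1). ∎
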